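\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,cite}

\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\diam}{\mathop{\rm diam}\nolimits}
\newcommand{\dv}{\mathop{\rm div}\nolimits}
\newcommand{\curl}{\mathop{\rm curl}\nolimits}
\newcommand{\0}{\Omega}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\w}{\widetilde}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{A Kesten-type bound for viscous fingering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a bubble of air which is blown at a constant rate into a viscous fluid filling a Hele-Shaw cell or a planar porous medium. The Rayleigh-Taylor condition is violated in this setting and the bubble develops branched fingers. When surface tension and an arbitrarily weak kinetic undercooling act on the interface, we prove that the radius of every classical solution grows at most like $t^{2/3+\e}$, however complicated its shape becomes. The fingering pattern has therefore dimension at least $3/2$, as in Kesten's theorem on diffusion limited aggregation. For surface tension alone we obtain the bound $t^{4/5}$ in a time-averaged sense. Both results rely on a Poincar\'e inequality for the capillary boundary condition which is uniform over all Jordan curves.
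\end{abstract}

\maketitle

\section{Introduction}

A fluid which displaces a more viscous one in a porous medium or a Hele-Shaw cell advances in the form of fingers. The linear mechanism was identified by Saffman and Taylor \cite{ST}. For the nonlinear Muskat problem, Escher, Matioc, and Matioc \cite{EMM} found a generalised Rayleigh-Taylor condition which delimits the stable regime. They also showed that the small finger-shaped equilibria of the unstable regime are themselves unstable, and pointed to the computations in \cite{HLS} for what happens next: the fingers split repeatedly and form a tree.

These trees have been measured with care in the radial geometry, where air is injected at the centre of a large cell. A pattern of radius $R$ has an area of order $R^{d}$ with $d\approx1.7$, see \cite{PS} for experiments and \cite{CMM} for recent simulations. Nearly the same exponent is seen in diffusion limited aggregation. For that random model Kesten \cite{Ke} proved that a cluster of $n$ particles has radius $O(n^{2/3})$, so that $d\geq3/2$. Estimates of this type were later obtained by Carleson and Makarov \cite{CM} for a deterministic Loewner evolution which imitates the Hele-Shaw flow, and by Losev and Smirnov \cite{LS} for the dielectric breakdown model.

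In each of these models the cluster can only grow, and a smallest scale is put in by hand. The free boundary problem with surface tension has neither property. The interface may recede, it obeys no comparison principle, and nothing is known to prevent arbitrarily thin necks and films. The theory available for Hele-Shaw and Muskat flows provides local well-posedness \cite{ES, EMM, MP} and, in the unstable regime, global solutions close to a circle \cite{YT, GGPS}. We know of no earlier sublinear bound for the radius of a fully developed pattern.

Here we prove such a bound, with Kesten's exponent. We assume that the pressure jump across the interface is $\gamma\kappa+\beta V$, where $\kappa$ is the curvature, $V$ the normal velocity, $\gamma>0$ the surface tension coefficient, and $\beta$ the coefficient of kinetic undercooling, cf. \cite{DM}. If the injection rate is $Q$ and $0<\beta\leq\gamma/Q$, then every classical solution satisfies
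\begin{equation}\label{eq:intro}
R(t)\leq C_\e(1+t)^{2/3+\e}\qquad\text{for all $\e>0$.}
\end{equation}
For $\beta=0$ we do not reach \eqref{eq:intro}. In that case we prove a time-averaged bound with the exponent $4/5$.

Estimate \eqref{eq:intro} comes from a local principle. If the air reaches the centre of an initially empty disc of large radius $r$ within time $T$, and spends the energy $W$ in that disc, then roughly $WT\gtrsim\beta r^{3}$. Since the pump supplies an energy of order $t$ up to time $t$, this leads to $R^3\lesssim t^2$. The main difficulty is to show that the air screens the flow as it would without surface tension, although the boundary values $\gamma\kappa$ are not under control. We overcome it with a Poincar\'e inequality which uses only that the interface is a simple closed curve.

Several ideas are adapted from elsewhere. Following a finger backwards through a chain of first hitting times is due to Kesten \cite{Ke}. The use of Wirtinger's inequality on concentric circles is Carleman's method, see \cite{GM}, and weighted lengths are handled as in Brakke's work \cite{Br}. Lemma \ref{L:area} is motivated by the determinant estimates for divergence-free tensors in \cite{Se}, and its proof uses that a tree-like path encloses no area, cf. \cite{HL}. The time-averaged form of our bound for $\beta=0$ is modelled on \cite{KO}.

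Section 2 contains the equations and the statements of our three theorems. The Poincar\'e inequality is established in Section 3 and the local principle, Theorem \ref{T:2}, in Section 4. In Section 5 we estimate the work done by the pump and deduce Theorems \ref{T:1} and \ref{T:3}. A weak-type estimate needed in Section 3 is deferred to the Appendix.

\section{The model and the main results}

At time $t$ the air occupies the interior $B(t)\subset\R^2$ of a Jordan curve $\G(t)$, and the fluid occupies the exterior $\0(t)$. The unit normal $\nu$ points into the fluid, $V$ is the velocity of $\G(t)$ in the direction $\nu$, and the curvature $\kappa$ is positive when $B(t)$ is a disc. We normalise the mobility to be one and the pressure of the air to be zero. By Darcy's law the fluid velocity is $\nabla u$, where $-u$ is the pressure. Given $Q>0$, $\gamma>0$, and $\beta\geq0$, the motion is described by
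\begin{equation}\label{eq:S}
\left\{\begin{array}{rllll}
\Delta u&=&0&\text{in}&\0(t),\\[1ex]
\p_\nu u&=&V&\text{on}&\G(t),\\[1ex]
u&=&\gamma\kappa+\beta V&\text{on}&\G(t),\\[1ex]
u&=&\dfrac{Q}{2\pi}\log|x|+O(1)&\text{as}&|x|\to\infty.
\end{array}\right.
\end{equation}
A {\em classical solution} on $[0,T_*)$, $0<T_*\leq\infty$, consists of a smooth family of smooth Jordan curves $\G(t)$ which surround the inlet, that is $0\in B(t)$, and a function $u$, smooth up to the interface, such that \eqref{eq:S} holds.

We write $D(x,r)$ for the open disc with centre $x$ and radius $r$, and $D_r:=D(0,r)$. The length of a set $E\subset\G(t)$ is denoted by $|E|$. Let $A(t)$ be the area of $B(t)$ and set
\[
P(t):=|\G(t)|,\qquad R(t):=\max_{x\in\G(t)}|x|.
\]
Then
\begin{equation}\label{eq:triv}
A(t)=A(0)+Qt\qquad\text{and}\qquad (A(t)/\pi)^{1/2}\leq R(t)\leq P(t)/2.
\end{equation}
By the {\em data} we mean the five numbers $Q,\gamma,\beta,A(0),P(0)$. Our principal result is the following.

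\begin{thm}\label{T:1}
Let $0<\beta\leq\gamma/Q$ and $\e>0$. There is a constant $C$, depending only on $\e$ and the data, such that every classical solution of \eqref{eq:S} satisfies
\[
R(t)\leq C(1+t)^{2/3+\e}\qquad\text{for all $t\in[0,T_*)$.}
\]
\end{thm}

\begin{rem}
By \eqref{eq:triv}, an equivalent statement is that $A(t)\geq c_\e R(t)^{3/2-\e}$ for every $\e>0$. In particular, every global solution satisfies
\[
\liminf_{t\to\infty}\frac{\log A(t)}{\log R(t)}\geq\frac32.
\]
The theorem is an a priori estimate, with a constant independent of $T_*$, and does not assert that solutions exist globally. The measurements in \cite{PS} suggest that the exponent $2/3$ is not optimal.
\end{rem}

To state the local result behind Theorem \ref{T:1}, we define the rate of dissipation in a set $E\subset\R^2$ by
\[
\cD_t(E):=\int_{\0(t)\cap E}|\nabla u|^2\,dx+\beta\int_{\G(t)\cap E}V^2\,ds.
\]
A triple $(x,r,I)$, with $r>0$ and $I=[t_0,t_1]\subset[0,T_*)$, is called a {\em passage} if
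\[
D(x,r)\cap\ov{B(t_0)}=\emptyset\qquad\text{and}\qquad x\in\ov{B(t_1)}.
\]
Its {\em radius} is $r$, its {\em duration} is $T:=t_1-t_0$, and its {\em cost} is
\[
W:=\int_I\cD_t(D(x,r))\,dt+\gamma\sup_{t\in I}|\G(t)\cap D(x,r)|.
\]

\begin{thm}\label{T:2}
For each $\e>0$ there is $c_\e>0$, depending only on $\e$, with the following property. For all $Q,\gamma,\beta>0$, every passage of a classical solution of \eqref{eq:S} satisfies
\begin{equation}\label{eq:pass}
\Big(1+\frac{W}{\gamma r}\Big)^{1+\e}\Big(\frac{\gamma T}{\beta r^2}+\frac{\beta}{r}\Big)\geq c_\e.
\end{equation}
\end{thm}

The restriction $\beta\leq\gamma/Q$ in Theorem \ref{T:1} serves only to bound the work done by the pump. Positivity of $\beta$ is needed at a single place, namely in \eqref{eq:transport}. There it limits the surface energy which thin films of fluid can carry by moving sideways through the air. Without it we have:

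\begin{thm}\label{T:3}
Let $\beta=0$. There is a constant $C$, depending only on the data, such that every classical solution of \eqref{eq:S} satisfies $P(t)\leq C(1+t)$ on $[0,T_*)$ and
\[
\Big(\frac1t\int_0^tR(t')^{-1/2}\,dt'\Big)^{-2}\leq Ct^{4/5}\qquad\text{for $1\leq t<T_*$.}
\]
In particular, $\liminf_{t\to\infty}t^{-4/5}R(t)<\infty$ for every global solution.
\end{thm}

\section{A Poincar\'e inequality for the capillary boundary condition}

Time plays no role in this section, and $C$ denotes absolute constants. Our aim is the following estimate.

\begin{prop}\label{P:poincare}
Let $\G$ be a smooth Jordan curve with exterior $\0$, let $\gamma>0$, and let $u\in C^\infty(\ov\0)$. If $y\in\G$ and $\G\not\subset\ov{D(y,4\rho)}$, then
\[
\|u\|_{L^2(\0\cap D(y,\rho))}\leq C\int_{\0\cap D(y,4\rho)}|\nabla u|\,dx+C\int_{\G\cap D(y,4\rho)}\Big(|u-\gamma\kappa|+\frac{\gamma}{\rho}\Big)\,ds.
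\]
\end{prop}

The usual Sobolev inequality would produce the boundary term $\int_\G|u|\,ds$, and hence the total curvature of $\G$. The next lemma replaces this term by quantities in which cancellation can be used. We write $a\times b:=a_1b_2-a_2b_1$ for $a,b\in\R^2$.

\begin{lemma}\label{L:area}
Let $U$ be a bounded Jordan domain with piecewise smooth boundary, and let $z:[0,L]\to\p U$ be a positively oriented arc length parametrisation. Let $v$ be smooth near $\ov U$, with $v(z(0))=0$, and put
\[
N(s):=\int_0^sv\,dz\in\R^2,\qquad F:=\int_U|\nabla v|\,dx.
\]
Then
\[
\int_Uv^2\,dx\leq\frac12\int_0^LN\times dN+CF(F+\|N\|_\infty).
\]
\end{lemma}

\begin{proof}
Call $\mu\neq0$ regular if it is a regular value of both $v|_{\ov U}$ and $v\circ z$ and is not attained at a corner. By Sard's theorem almost every $\mu$ is regular. For such $\mu$ the set $\{v=\mu\}\cap\ov U$ is a finite disjoint union of smooth {\em level curves} $\sigma$, each of which is a loop in $U$ or a crosscut of $U$. We orient them so that $\{v>\mu\}$ lies on the left. Then a crosscut runs from a point $a_\sigma$, where $v\circ z$ decreases, to a point $b_\sigma$, where $v\circ z$ increases.

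We first show that every level curve $\sigma$ of a regular level $\mu$ satisfies
\begin{equation}\label{eq:diam}
|\mu|\diam\sigma\leq2(F+2\|N\|_\infty).
\end{equation}
Let $[p,q]$ be the projection of $\sigma$ on the $x_1$-axis, and assume $p<q$. Choose a subarc of $\sigma$ which joins the lines $x_1=p$ and $x_1=q$ and otherwise lies strictly between them. Prolong it vertically at both ends until it first meets $\p U$. This gives a simple crosscut, with end points $z(s_1)$ and $z(s_2)$, along which the integral of $v\,dx_1$ is $\pm\mu(q-p)$. Together with $z([s_1,s_2])$ it bounds a subdomain of $U$, so Green's formula yields $|\mu|(q-p)\leq F+2\|N\|_\infty$. The same holds for the projection on the $x_2$-axis, and \eqref{eq:diam} follows.

Choose, in a measurable way, a point $m_\sigma\in\sigma$ on every level curve, with $m_\sigma=a_\sigma$ for crosscuts. Let $m$ be the function which equals $m_\sigma$ on $\sigma$. It is defined almost everywhere with respect to $|\nabla v|\,dx$ in $U$, and with respect to $|dv|$ on $[0,L]$, where $dv:=(v\circ z)'\,ds$. For bounded Borel functions $f$ on $\p U$ the area formula gives
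\begin{equation}\label{eq:pair}
\int_0^Lf\,dv=\int_\R\sum_\sigma\big(f(b_\sigma)-f(a_\sigma)\big)\,d\mu,
\end{equation}
the sum being taken over the crosscuts of level $\mu$. Define
\[
Z(s):=-\int_0^sm\,dv.
\]
By \eqref{eq:pair} we have $Z(L)=0$. Let $s<s'$ be the parameters of the two ends of a level curve. Since level curves are disjoint, any other one has either both ends or no end in $z((s,s'))$. Hence \eqref{eq:pair} gives $Z(s)=Z(s')$. Applying \eqref{eq:pair} once more, now to $f=Z\times m$, we find that
\begin{equation}\label{eq:tree}
\int_0^LZ\times dZ=0.
\end{equation}

The Lipschitz curve $\w N:=vz+Z$ starts and ends at $0$, and $d(\w N-N)=(z-m)\,dv$. By the coarea formula, the total variation of $\w N-N$ is
\[
\int_\R\sum_\sigma|b_\sigma-a_\sigma|\,d\mu\leq F.
\]
An integration by parts therefore shows that
\begin{equation}\label{eq:NN}
\Big|\int_0^L\w N\times d\w N-\int_0^LN\times dN\Big|\leq CF(F+\|N\|_\infty).
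\end{equation}
On the other hand, \eqref{eq:tree} and an integration by parts give
\[
\int_0^L\w N\times d\w N=\int_0^Lv^2\,z\times dz-2\int_0^Lv\,(z\times m)\,dv.
\]
The first integral on the right equals $\int_U\dv(v^2x)\,dx$. For the second one, note that $\int_\sigma m_\sigma\cdot\nabla v/|\nabla v|\,ds$ equals $(b_\sigma-a_\sigma)\times m_\sigma$ for a crosscut and vanishes for a loop. By \eqref{eq:pair} and the coarea formula, the second integral is thus $\int_Uv\,m\cdot\nabla v\,dx$. Altogether
\[
\frac12\int_0^L\w N\times d\w N=\int_Uv^2\,dx+\int_Uv\,(x-m)\cdot\nabla v\,dx.
\]
By \eqref{eq:diam} the last integral is at most $2F(F+2\|N\|_\infty)$ in absolute value. Together with \eqref{eq:NN} this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:poincare}]
After a translation and a dilation, which replaces $\gamma$ by $\gamma/\rho$, we may take $y=0$ and $\rho=1$. Put $g:=u-\gamma\kappa$ on $\G$, let $w$ be the extension of $u$ by zero to $\R^2$, and set
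\[
\Theta:=\int_{\0\cap D_4}|\nabla u|\,dx+\int_{\G\cap D_4}(|g|+\gamma)\,ds.
\]

{\em Step 1.} We claim that
\begin{equation}\label{eq:half}
\|w\|_{L^{1/2}(D_3)}\leq C\Theta.
\end{equation}
If $\tau$ is the unit tangent of $\G$, then $\p_s\tau=-\kappa\nu$. Hence, in the sense of distributions,
\begin{equation}\label{eq:force}
\nabla w=f+\dv M,\qquad f:=1_\0\nabla u\,dx+g\nu\,ds,\qquad M:=-\gamma\,\tau\otimes\tau\,ds.
\end{equation}
The measures $f$ and $M$ have total mass at most $C\Theta$ in $D_4$.

The interior of $\G$ is open and connected, and it meets both $D_1$ and the complement of $\ov{D_4}$. It therefore contains an arc joining the two boundary circles of the annulus $Y:=D_4\setminus\ov{D_1}$. It follows that the preimage of $\ov\0\cap Y$ in the connected two-sheeted covering of $Y$ consists of two disjoint, relatively closed copies of $\ov\0\cap Y$. Lift $w$, $f$, and $M$ to one copy and extend them by zero. The lifted objects still satisfy $\nabla w=f+\dv M$.

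By Lemma \ref{L:weak}, on the part of the covering above $\{2<|x|<3\}$ the lifted function differs from a constant by at most $C\Theta$ in $L^{1/2}$. As it vanishes on at least half of this set, the constant is itself bounded by $C\Theta$. Thus $\|w\|_{L^{1/2}(D_3\setminus D_2)}\leq C\Theta$. Now apply Lemma \ref{L:weak} in $D_4$ to find $k\in\R$ with $\|w-k\|_{L^{1/2}(D_3)}\leq C\Theta$. The preceding bound forces $|k|\leq C\Theta$, which proves \eqref{eq:half}.

{\em Step 2.} Let $\eta$ be a smooth radial function which equals $1$ on $D_1$, decreases strictly for $1<|x|<2$, and vanishes outside $D_2$. Put $\chi:=\eta^3$ and $v:=\chi u$. Choose $\xi\in(3,4)$ such that $\p D_\xi$ is transversal to $\G$. Since $\G\not\subset\ov{D_4}$, the set $\G\cap D_\xi$ consists of finitely many crosscuts of $D_\xi$. Every component $U$ of $\0\cap D_\xi$ is thus a piecewise smooth Jordan domain whose boundary contains an arc of $\p D_\xi$. We start the parametrisation of $\p U$ on such an arc.

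Only the components which meet $D_2$ matter. For these, $\G_U:=\G\cap\p U$ meets $D_2$ because $0\notin U$, and so $|\G_U|\geq1$. Hence
\[
\Theta_U:=\int_U|\nabla v|\,dx+\int_{\G_U}(|g|+\gamma)\,ds\geq\gamma.
\]
Along $\G$ we have $d\nu=\kappa\,dz$ for either orientation. The curve $N$ of Lemma \ref{L:area} can therefore be written as
\[
N=\gamma\chi\nu+S,\qquad S(0)=0,\qquad dS=\chi g\,dz-\gamma\nu\,d\chi.
\]
The total variation of $S$ is at most $C\Theta_U$. Consequently $\|N\|_\infty\leq C\Theta_U$ and
\[
\Big|\int N\times dN\Big|\leq\gamma^2\Big|\int_{\G_U}\chi^2\kappa\,ds\Big|+C\Theta_U^2.
\]
For almost every $\lambda\in(0,1)$ the set $\G_U\cap\{\chi^2>\lambda\}$ consists of a finite number $n(\lambda)$ of transversal crosscuts of the disc $\{\chi^2>\lambda\}$. On each of them $|\int\kappa\,ds|\leq2\pi$. Indeed, close the crosscut by an arc of the circle. This arc turns by an angle in $(0,2\pi)$, the two exterior angles lie in $(0,\pi)$, and the total turning of the resulting Jordan curve is $2\pi$. It follows that
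\[
\Big|\int_{\G_U}\chi^2\kappa\,ds\Big|\leq2\pi\int_0^1n(\lambda)\,d\lambda=\pi\int_{\G_U}|\p_s(\chi^2)|\,ds\leq C|\G_U|.
\]
Lemma \ref{L:area} now yields $\|v\|_{L^2(U)}\leq C\Theta_U$. We sum over $U$ and use H\"older's inequality to obtain
\[
\|v\|_{L^2(\0)}\leq C\Theta+C\int_\0\eta^2|u|\,dx\leq C\Theta+C\|v\|_{L^2(\0)}^{2/3}\|w\|_{L^{1/2}(D_3)}^{1/3}.
\]
By Young's inequality and \eqref{eq:half} we arrive at $\|v\|_{L^2(\0)}\leq C\Theta$, as required.
\end{proof}

\section{The cost of a passage}

We begin with a localised energy balance. Let $\Phi\in C_c^\infty(\R^2)$. At a given time, let $\Psi$ be any compactly supported Lipschitz function with $\Psi=\Phi$ on $\G=\G(t)$. We have
\[
\frac{d}{dt}\int_\G\Phi\,ds=\int_\G(\Phi\kappa+\p_\nu\Phi)V\,ds,\qquad\int_\G\Phi uV\,ds=-\int_\0\nabla(\Psi u)\cdot\nabla u\,dx.
\]
Since $\gamma\kappa=u-\beta V$, it follows that
\begin{equation}\label{eq:local}
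\begin{aligned}
&\gamma\frac{d}{dt}\int_\G\Phi\,ds+\beta\int_\G\Phi V^2\,ds+\int_\0\Psi|\nabla u|^2\,dx\\
&\hspace{3cm}=-\int_\0u\,\nabla\Psi\cdot\nabla u\,dx+\gamma\int_\G V\p_\nu\Phi\,ds.
\end{aligned}
\end{equation}
Note that $\Psi$ may be chosen anew at each time.

Theorem \ref{T:2} will follow by iterating the next proposition, which finds inside a fast and cheap passage a much cheaper one.

\begin{prop}\label{P:step}
For each $\alpha\in(1/2,1)$ there are $\Lambda>1$ and $c>0$, depending only on $\alpha$, with the following property. If $\beta>0$ and a passage of radius $r$, duration $T$, and cost $W$ satisfies
\begin{equation}\label{eq:small}
\frac{\gamma T}{\beta r^2}\leq c\qquad\text{and}\qquad\frac{\beta W}{\gamma r^2}\leq c,
\end{equation}
then:
\begin{itemize}
\item[$(i)$] $W\geq\gamma r$;
\item[$(ii)$] there is a passage of radius $r/\Lambda$ with duration at most $\Lambda^{-\alpha}T$ and cost at most $\Lambda^{-2\alpha}W$.
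\end{itemize}
\end{prop}

\begin{proof}
Dividing lengths by $r$ and $u$ by $r^2$, with time unchanged, replaces $(Q,\gamma,\beta,W)$ by $(Q/r^2,\gamma/r^3,\beta/r,W/r^4)$. This leaves the statement invariant, so we consider a passage $(x,1,I)$ with $I=[t_0,t_1]$. The inlet lies in $B(t_0)$, hence outside $D(x,1)$. Therefore neither $B(t)$ nor $\G(t)$ is ever contained in $D(x,1)$.

Let $\Lambda=8n$, where $n\geq2$ is an integer, and let $J\geq6$ be an integer. We shall choose first $n$ and then $J$ large. Put
\[
\delta:=4^{-J},\qquad c:=\delta^2.
\]
Constants denoted by $C$ depend only on $\alpha$, and those denoted by $C_\Lambda$ only on $\alpha$ and $\Lambda$. We fix a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $[0,1/2]$ and $\zeta=0$ on $[1,\infty)$. For $t\in I$ we abbreviate
\[
\cD:=\cD_t(D(x,1)),\qquad\ell:=|\G(t)\cap D(x,1)|,\qquad\cH:=\cD+\delta^{-4}W^2.
\]
We have $\gamma\ell\leq W$, and \eqref{eq:small} gives $\beta\ell\leq\delta^2$ and $WT\leq\delta^4$. In particular
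\begin{equation}\label{eq:H}
\int_I\cH\,dt\leq2W.
\end{equation}
By the Cauchy-Schwarz inequality and \eqref{eq:small},
\begin{equation}\label{eq:transport}
\gamma\int_I\int_{\G\cap D(x,1)}|V|\,ds\,dt\leq\gamma\int_I\Big(\frac{\ell\cD}{\beta}\Big)^{1/2}dt\leq\Big(\frac{\gamma T}{\beta}\Big)^{1/2}W\leq\delta W.
\end{equation}

For $\delta\leq\rho\leq2^{-6}$ consider the boundary layer
\[
\0_\rho:=\{z\in\0(t)\cap D(x,3/4)\,:\,\dist(z,\G(t))<\rho\}.
\]
Let $\{y_i\}$ be a maximal $\rho$-separated subset of $\G\cap D(x,3/4+\rho)$. The discs $D(y_i,2\rho)$ cover $\0_\rho$, while the discs $\ov{D(y_i,8\rho)}$ lie in $D(x,1)$ and have bounded overlap. We apply Proposition \ref{P:poincare} in each of them, with $u-\gamma\kappa=\beta V$, and sum the squares. This gives
\begin{equation}\label{eq:layer}
\int_{\0_\rho}u^2\,dx\leq C\big(\rho^2\cD+\beta\ell\cD+\rho^{-2}\gamma^2\ell^2\big)\leq C\rho^2\cH.
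\end{equation}

{\em Step 1: little energy is stored in the interface.} Let $\Phi\geq0$ be a fixed cut-off function which equals $1$ on $D(x,1/2)$ and is supported in $D(x,3/4)$. At each time, one of the $J$ numbers $\rho=2^{-j}$, $J\leq j<2J$, satisfies
\[
\int_{\0_\rho\setminus\0_{\rho/2}}|\nabla u|^2\,dx\leq\cD/J.
\]
With $\Psi:=\Phi\,\zeta(\dist(\cdot,\G)/\rho)$ we get from \eqref{eq:layer} that
\[
\Big|\int_\0u\,\nabla\Psi\cdot\nabla u\,dx\Big|\leq C\|u\|_{L^2(\0_\rho)}\big(\rho^{-1}(\cD/J)^{1/2}+\cD^{1/2}\big)\leq CJ^{-1/2}\cH.
\]
We integrate \eqref{eq:local} from the time $t_0$, at which $\G$ does not meet $D(x,1)$. Using \eqref{eq:H} and \eqref{eq:transport}, we obtain
\begin{equation}\label{eq:stored}
\gamma\sup_{t\in I}|\G(t)\cap D(x,1/2)|\leq CJ^{-1/2}W.
\end{equation}
At some time in $I$ the curve $\G$ passes through $x$, and then $|\G\cap D(x,1/2)|\geq1$. Hence $(i)$ holds if $J$ is large.

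{\em Step 2: Wirtinger's inequality with an error term.} Fix $t\in I$ and $y\in\ov{D(x,1/8)}$. Let $\xi$ denote the distance from $y$, let $S_\xi:=\p D(y,\xi)$, and put
\[
d:=\dist(y,\ov B),\qquad G:=\{z\,:\,\dist(z,\ov B)>\delta\}.
\]
For $d<\xi<1/4$ the circle $S_\xi$ meets the connected set $\ov B$. Thus $S_\xi\cap G$ is a union of open arcs, of total length at most $2\pi\xi$, whose end points have distance $\delta$ from $\ov B$. Let $b(\xi)$ be the maximum of $|u|$ on $S_\xi\cap\{\dist(\cdot,\ov B)=\delta\}$, or zero if this set is empty.

On each arc we subtract from $u$ the affine function of arc length which has the same end values. This does not increase the $L^2$-norm of the tangential derivative $\p_su$. By Wirtinger's inequality, the $L^2$-norm of the difference is at most $2\xi$ times that of $\p_su$. As $\alpha^{-1/2}>1$, we deduce
\[
\int_{S_\xi\cap G}u^2\,ds\leq4\alpha^{-1/2}\xi^2\int_{S_\xi\cap G}(\p_su)^2\,ds+Cb(\xi)^2.
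\]
The mean value property on discs of radius $\delta$ shows that
\[
b(\xi)^2\leq C\delta^{-2}\int_{\0_{2\delta}\cap\{\dist(\cdot,S_\xi)<\delta\}}u^2\,dx,
\]
so $\int b^2\,d\xi\leq C\delta\cH$ by \eqref{eq:layer}. The rest of $S_\xi\cap\0$ lies in $\0_{2\delta}$, where \eqref{eq:layer} applies again. Hence, for $d<\xi<1/4$,
\begin{equation}\label{eq:wirt}
\int_{S_\xi\cap\0}u^2\,ds\leq4\alpha^{-1/2}\xi^2\int_{S_\xi\cap\0}(\p_su)^2\,ds+e(\xi),
\end{equation}
where $e\geq0$ and $\int e\,d\xi\leq C\delta\cH$.

{\em Step 3: screening.} We keep this notation and use \eqref{eq:local} with
\[
h(\xi):=(\Lambda^{-2}+\xi^2)^{-\alpha/2}\zeta(4\xi),\qquad\Phi:=h(\xi),\qquad\Psi:=h(\max\{\xi,d\}).
\]
The function $\Phi$ is independent of time and supported in $D(x,1/2)$, and $\Psi=\Phi$ on $\G$. Moreover,
\[
\xi|h'|\leq\alpha h+C\qquad\text{and}\qquad h+|h'|/\xi\leq C_\Lambda\qquad\text{on $(0,1/4]$.}
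\]
The gradient of $\Psi$ is radial and vanishes unless $d<\xi<1/4$. From $|u\,\p_\xi u|\leq\xi(\p_\xi u)^2+u^2/(4\xi)$ and \eqref{eq:wirt} we infer that
\begin{align*}
\Big|\int_\0u\,\nabla\Psi\cdot\nabla u\,dx\Big|&\leq\alpha^{-1/2}\int_{\0\cap\{d<\xi<1/4\}}\xi|h'|\,|\nabla u|^2\,dx+C_\Lambda\delta\cH\\
&\leq\alpha^{1/2}\int_\0\Psi|\nabla u|^2\,dx+C\cD+C_\Lambda\delta\cH.
\end{align*}
Set $E:=\beta\int_\G\Phi V^2\,ds+\int_\0\Psi|\nabla u|^2\,dx$. Then \eqref{eq:local} gives
\begin{equation}\label{eq:E}
(1-\alpha^{1/2})E\leq C\cD+C_\Lambda\delta\cH+C_\Lambda\gamma\int_{\G\cap D(x,1)}|V|\,ds-\gamma\frac{d}{dt}\int_\G\Phi\,ds.
\end{equation}

Next we check that
\begin{equation}\label{eq:inner}
\cD_t(D(y,1/\Lambda))\leq C\Lambda^{-\alpha}(E+\cD).
\end{equation}
If $d\leq1/\Lambda$, this holds because $\Psi\geq\Lambda^\alpha/2$ on $D(y,1/\Lambda)$. If $d>1/\Lambda$, put $d':=\min\{d,1/8\}$. The function $|\nabla u|^2$ is subharmonic in $D(y,d')\subset\0$, so
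\[
\cD_t(D(y,1/\Lambda))\leq(\Lambda d')^{-2}\int_{D(y,d')}|\nabla u|^2\,dx.
\]
For $d>1/8$ the right-hand side is at most $64\Lambda^{-2}\cD$. For $d\leq1/8$ we have $\Psi\geq d^{-\alpha}/2$ on $D(y,d)$, so it is at most $2(\Lambda d)^{-2}d^\alpha E\leq2\Lambda^{-\alpha}E$. This proves \eqref{eq:inner}.

We integrate \eqref{eq:E} and \eqref{eq:inner} over an arbitrary interval $I'\subset I$, and use \eqref{eq:H}, \eqref{eq:transport}, and \eqref{eq:stored}. The outcome is
\begin{equation}\label{eq:screen}
\begin{aligned}
&\int_{I'}\cD_t(D(y,1/\Lambda))\,dt+\gamma\sup_{t\in I'}|\G(t)\cap D(y,1/\Lambda)|\\
&\hspace{3cm}\leq C_1\Lambda^{-\alpha}\int_{I'}\cD\,dt+C_\Lambda J^{-1/2}W
\end{aligned}
\end{equation}
for all $y\in\ov{D(x,1/8)}$, with a constant $C_1\geq1$ which depends only on $\alpha$.

{\em Step 4: following the finger backwards.} Put $x_0:=x$ and $s_0:=t_1$. Suppose that $j<n$ and that we have found $s_j\in I$ and $x_j\in\ov{B(s_j)}$ with $|x_j-x|\leq j/\Lambda$. The continuous function $t\mapsto\dist(x_j,\ov{B(t)})$ is at least $7/8$ at $t_0$ and vanishes at $s_j$. Let $s_{j+1}\in(t_0,s_j)$ be the first time at which it equals $1/\Lambda$, and let $x_{j+1}$ be a point of $\ov{B(s_{j+1})}$ nearest to $x_j$.

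In this way we obtain $n$ passages $(x_j,1/\Lambda,[s_{j+1},s_j])$, $0\leq j<n$. Their centres lie in $\ov{D(x,1/8)}$ and their time intervals do not overlap. By \eqref{eq:screen}, their durations $T_j$ and costs $W_j$ satisfy
\[
\sum_jT_j\leq T,\qquad\sum_jW_j\leq C_1\Lambda^{-\alpha}W+nC_\Lambda J^{-1/2}W.
\]
Fix $\Lambda$ so large that $48C_1\leq\Lambda^{1-\alpha}$. Then fix $J$ so large that $(i)$ holds and $nC_\Lambda J^{-1/2}\leq C_1\Lambda^{-\alpha}$. There is an index $j$ for which neither $T_j$ nor $W_j$ exceeds three times its average. For this index
\[
T_j\leq24\Lambda^{-1}T\leq\Lambda^{-\alpha}T,\qquad W_j\leq48C_1\Lambda^{-1-\alpha}W\leq\Lambda^{-2\alpha}W,
\]
which is $(ii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
Choose $\alpha\in(1/2,1)$ with $(2-\alpha)/(2\alpha-1)\leq1+\e$, and let $\Lambda$ and $c$ be given by Proposition \ref{P:step}. Suppose that some passage violates \eqref{eq:pass} with $c_\e:=c\Lambda^{-2}$. Put $X:=1+W/(\gamma r)$, and let $k$ be the least integer with $\Lambda^{(2\alpha-1)k}\geq X$. Then $\Lambda^k\leq\Lambda X^{1/(2\alpha-1)}$.

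Let $0\leq j\leq k$, and consider a passage of radius $r_j:=\Lambda^{-j}r$, duration $T_j\leq\Lambda^{-\alpha j}T$, and cost $W_j\leq\Lambda^{-2\alpha j}W$. It satisfies \eqref{eq:small}, because
\begin{align*}
\frac{\gamma T_j}{\beta r_j^2}&\leq\Lambda^{(2-\alpha)k}\frac{\gamma T}{\beta r^2}\leq\Lambda^2X^{1+\e}\frac{\gamma T}{\beta r^2}\leq c,\\
\frac{\beta W_j}{\gamma r_j^2}&\leq\Lambda^{(2-2\alpha)k}X\frac{\beta}{r}\leq\Lambda^2X^{1+\e}\frac{\beta}{r}\leq c.
\end{align*}
By induction and part $(ii)$ of the proposition, such a passage exists for every $j\leq k$. Part $(i)$, applied to the last one, gives
\[
1\leq\frac{W_k}{\gamma r_k}\leq\Lambda^{-(2\alpha-1)k}(X-1)<1,
\]
a contradiction.
\end{proof}

\section{The growth of the bubble}

In this section $C$ and $c$ denote positive constants which depend only on the data, and on $\e$ where it occurs. We first show that the work of the pump grows essentially linearly. This needs an argument, since the pressure required to inflate a finely corrugated bubble can be large.

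\begin{lemma}\label{L:work}
Let $0\leq\beta\leq\gamma/Q$. Then, for all $t\in[0,T_*)$ and $\xi>0$,
\[
P(t)\leq C(1+t)\qquad\text{and}\qquad\int_0^t\cD_{t'}(D_\xi)\,dt'\leq C(1+t)\log(2+\xi).
\]
\end{lemma}

\begin{proof}
Fix a time, put $\cD:=\cD_t(D_{4R})$, and let $\ov u$ be the mean of $u$ over $\p D_{4R}$. Outside $\ov{D_R}$ the function $u$ is the sum of $(Q/2\pi)\log|x|$, a constant, and decaying Fourier modes. Green's formula and this expansion give
\begin{equation}\label{eq:energy}
\gamma P'+\cD=\int_{\p D_{4R}}u\,\frac{x}{|x|}\cdot\nabla u\,ds\leq Q\ov u.
\end{equation}

To bound $\ov u$, rotate the plane so that the projection of $\G$ on the $x_1$-axis is $[a,R]$, where $-R\leq a<0$. Let $z_-$ and $z_+$ be the highest points of $\G$ on the lines $x_1=a$ and $x_1=R$. For $H\in(2R,3R)$, consider the path which runs vertically from $z_-$ up to the height $H$, then horizontally, and then vertically down to $z_+$. Together with one of the two arcs of $\G$ between $z_-$ and $z_+$, it bounds a subdomain of $\0\cap D_{4R}$. Along that arc $|\int\kappa\,dx_1|\leq2$, because $\kappa\,dx_1=d\nu_1$. Green's formula for the form $u\,dx_1$ thus yields
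\[
\int_a^Ru(x_1,H)\,dx_1\leq\int_{\0\cap D_{4R}}|\nabla u|\,dx+2\gamma+\beta\int_\G|V|\,ds.
\]
By the Poincar\'e and trace inequalities in $D_{4R}\setminus\ov{D_{2R}}$, the mean of $u$ over the rectangle $(a,R)\times(2R,3R)$ differs from $\ov u$ by at most $C\cD^{1/2}$. Hence
\[
\ov u\leq C\cD^{1/2}+\frac{2\gamma+(\beta P\cD)^{1/2}}{R}.
\]

We insert this into \eqref{eq:energy} and use
\[
\frac{Q(\beta P\cD)^{1/2}}{R}\leq\frac45\cD+\frac{5\beta Q^2P}{16R^2}.
\]
Since $\pi R^2\geq A$ and $\beta Q\leq\gamma$, the result is
\begin{equation}\label{eq:ode}
\gamma P'+\frac{\cD}{10}\leq C+\theta\,\frac{A'}{A}\,\gamma P,\qquad\theta:=\frac{5\pi}{16}<1.
\end{equation}
Thus $(A^{-\theta}P)'\leq CA^{-\theta}$, and so $P\leq CA\leq C(1+t)$. The right-hand side of \eqref{eq:ode} is therefore bounded, which gives $\int_0^t\cD\,dt'\leq C(1+t)$.

Finally, each decaying Fourier mode has less Dirichlet energy outside $D_{4R}$ than in $D_{4R}\setminus D_{2R}$. Hence
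\[
\cD_t(D_\xi)\leq2\cD+\frac{Q^2}{2\pi}\log^+\frac{\xi}{4R}.
\]
As $R\geq c$ by \eqref{eq:triv}, the second estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1}]
Since $2R(0)\leq P(0)$, it suffices to consider times $t$ with $R:=R(t)\geq2R(0)$. Choose $x\in\G(t)$ with $|x|=R$. Then $(x,R/2,[0,t])$ is a passage. By \eqref{eq:triv} and Lemma \ref{L:work} we have $R\leq C(1+t)$, and the cost of the passage satisfies $W\leq C(1+t)\log(2+t)$. Theorem \ref{T:2} now gives
\[
\Big(\frac{(1+t)\log(2+t)}{R}\Big)^{1+\e}\,\frac{1+t}{R^2}\geq c,
\]
that is, $R^{3+\e}\leq C(1+t)^{2+\e}\log^{1+\e}(2+t)$. Since $(2+\e)/(3+\e)<2/3+\e$, the theorem is proved.
\end{proof}

For the last theorem we use Beurling's estimate, see \cite{GM}: if $K$ is a continuum, then the harmonic measure from infinity of the part of $K$ in a disc of radius $\rho$ is at most an absolute constant times $(\rho/\diam K)^{1/2}$.

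\begin{proof}[Proof of Theorem \ref{T:3}]
The bound for $P$ is contained in Lemma \ref{L:work}. With \eqref{eq:triv} it implies $P\leq CR^2$, so we can fix $c_0>0$, depending only on the data, such that $\rho:=c_0P^{1/2}\leq R/30$ at all times.

Let $v$ be the bounded harmonic function in $\0$ with $v=\gamma\kappa$ on $\G$. Then $(u-v)/Q$ is the Green function of $\0$ with pole at infinity. Hence
\begin{equation}\label{eq:P0}
\gamma P'=\int_\G v\,\p_\nu u\,ds=Qv(\infty)-\|\nabla v\|_{L^2(\0)}^2.
\end{equation}
Let $\omega$ be the harmonic measure from infinity of the continuum $K:=\{\dist(\cdot,\ov B)\leq\rho\}$, so that $v(\infty)=\int v\,d\omega$. Take a maximal $\rho$-separated set $\{y_i\}\subset\G$, and divide $\p K$ into disjoint Borel sets $E_i\subset D(y_i,2\rho)$.

If $z\in E_i$, then $D(z,\rho)\subset\0\cap D(y_i,3\rho)$. Moreover $\diam\G\geq R>24\rho$, so Proposition \ref{P:poincare} applies to $v$ in $D(y_i,3\rho)$. With the mean value property it gives
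\[
|v(z)|\leq C\|\nabla v\|_{L^2(\0\cap D(y_i,12\rho))}+C\gamma\rho^{-2}|\G\cap D(y_i,12\rho)|.
\]
By Beurling's estimate, $\sum_i\omega(E_i)^2\leq\max_i\omega(E_i)\leq C(\rho/R)^{1/2}$. The discs $D(y_i,12\rho)$ have bounded overlap, and therefore
\[
v(\infty)\leq C(\rho/R)^{1/4}\|\nabla v\|_{L^2(\0)}+C(\rho/R)^{1/2}\rho^{-2}P.
\]
From \eqref{eq:P0}, Young's inequality, and the choice of $\rho$ we conclude that
\[
P'\leq CP^{1/4}R^{-1/2}.
\]

Put $Y(t):=1+\int_0^tR^{-1/2}\,dt'$. The last inequality shows that $R\leq P\leq CY^{4/3}$. Hence $Y'\geq cY^{-2/3}$, and so $Y^{5/3}\geq1+ct$. For $t\geq1$ this means that
\[
\int_0^tR^{-1/2}\,dt'\geq ct^{3/5},
\]
which is the asserted bound. If a global solution satisfied $t^{-4/5}R(t)\to\infty$, this integral would be $o(t^{3/5})$. This proves the last claim.
\end{proof}

\section{Appendix}

The following consequence of the Calder\'on-Zygmund theorem was used in the proof of Proposition \ref{P:poincare}. A covering of a planar annulus is given the flat structure induced by the plane.

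\begin{lemma}\label{L:weak}
Let $Y$ be a disc or the connected two-sheeted covering of an annulus, and let $Y'$ be a connected open set with compact closure in $Y$. Suppose that $w\in L^1(Y)$ satisfies $\nabla w=f+\dv M$, where $f$ and $M$ are finite vector-valued and matrix-valued measures. Then there is $k\in\R$ with
\[
\|w-k\|_{L^{1/2}(Y')}\leq C(Y,Y')\,\Xi,\qquad\Xi:=|f|(Y)+|M|(Y).
\]
\end{lemma}

\begin{proof}
Cover $\ov{Y'}$ by finitely many small discs with connected union, and compare the constants on overlapping discs. This reduces the claim to $Y=D_2$ and $Y'=D_1$. By mollification we may assume that $w$, $f$, and $M$ are smooth in $D_{7/4}$.

Choose $\eta\in C_c^\infty(D_{7/4})$ with $\eta=1$ on $D_{3/2}$, and put
\[
q:=\eta f+\dv(\eta M),\qquad w_0:=\Delta^{-1}\dv q,
\]
where $\Delta^{-1}$ is the convolution with $(2\pi)^{-1}\log|x|$. The operator $\nabla\Delta^{-1}$ has a locally integrable kernel, and $\nabla^2\Delta^{-1}$ maps $L^1$ into weak $L^1$, see \cite{St}. On a set of finite measure, weak $L^1$ embeds into $L^{1/2}$. Hence $\|w_0\|_{L^{1/2}(D_1)}\leq C\Xi$.

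In $D_{3/2}$ we have $q=\nabla w$, so that there
\[
\curl q=0\qquad\text{and}\qquad\nabla(w-w_0)=q-\nabla\Delta^{-1}\dv q=\nabla^\perp\Delta^{-1}\curl q.
\]
When the last expression is evaluated at a point of $D_1$, we may cut off the singularity of the kernel, since $\curl q$ vanishes near it. Moving all derivatives from $\eta f$ and $\eta M$ onto the resulting smooth kernel, we get $|\nabla(w-w_0)|\leq C\Xi$ in $D_1$. The lemma follows with $k:=(w-w_0)(0)$.
\end{proof}

\end{document}
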